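\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
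\newcommand{\bn}{\mathbf{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\vt}{\vartheta}
\newcommand{\Dd}{D_t^{\dagger}}
\newcommand{\np}{\nabla_0^{\perp}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title[The Benjamin--Ono equation on a thin pycnocline]{The Benjamin--Ono equation on a thin pycnocline: justification down to the Miles--Howard threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We justify the two-layer Benjamin--Ono equation from the Euler equations without surface tension, viscosity, diffusion or analyticity. The two layers are separated by a pycnocline whose thickness $d$ tends to zero with the wave amplitude $\ve$. We prove that the approximation holds for well-prepared data on the whole nonlinear time scale, and that it is stable in Sobolev spaces with polynomial bounds, as soon as the Richardson number of the wave exceeds $\frac14$. This allows $d\sim\ve^2$, where the shear is of size $\ve^{-1}$ and acts for a time $\ve^{-2}$. The scale $d\sim\ve^2$ is sharp for every density profile, and the constant $\frac14$ is sharp for an explicit class of profiles: below the threshold, perturbations are amplified by more than any power of $\ve^{-1}$. The main tool is a Miles--Howard theorem for unsteady, non-parallel flows, obtained by conjugating the linearized equations with a square root of the material derivative.
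\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Benjamin--Ono equation}
Long internal waves of small amplitude in a deep fluid are commonly described by the Benjamin--Ono (BO) equation
\begin{equation}\label{BO}
\partial_TA-\frac{\gamma}{2}|\mathrm D|\partial_YA+\frac32A\partial_YA=0 .
\end{equation}
The model goes back to Benjamin \cite{Ben}, Davis and Acrivos \cite{DA} and Ono \cite{Ono}, who considered a fluid whose density varies continuously across a layer, the pycnocline. The coefficients in \eqref{BO} are those of the two-layer idealization, in which a shallow layer of density $1$ lies under an infinitely deep layer of density $\gamma\in(0,1)$; see \cite{BLS}.

\subsubsection{Full justification}
The two-layer Euler equations are ill-posed in Sobolev spaces because of the Kelvin--Helmholtz instability \cite{KL}. The known justifications of \eqref{BO} therefore add surface tension. Ohi and Iguchi \cite{OI} obtained a result on a short time interval. Paulsen \cite{Pau}, building on the stability criterion of Lannes \cite{Lan}, reached the nonlinear time scale.

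There is, however, no surface tension between two layers of water. What protects a real wave is the thickness of the pycnocline. A steady parallel flow has no growing mode if its Richardson number is at least $\frac14$, by the theorem of Miles \cite{Mil} and Howard \cite{How}. Bogucki and Garrett \cite{BG} applied this criterion formally to long waves. They predicted the critical amplitude $2\sqrt{dH}$ for a pycnocline of thickness $d$ and a shallow layer of depth $H$. A law of this type is seen in experiments \cite{Fru}.

Rigorous results on the limit $d\to0$, which is raised as a problem in \cite{DLS}, are scarce. It is understood for steady waves \cite{Jam,CW}, for the hydrostatic equations with added diffusivity \cite{ABD}, and for the equations linearized about rest \cite{Fra}. The computations in \cite{Fra} suggest that it fails in Sobolev spaces in the presence of a fixed shear. We know of no Sobolev result for the nonlinear inviscid evolution.

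The difficulty is the following. Take $H=1$. A BO wave has amplitude $\ve$ and wavelength $\ve^{-1}$, and it evolves over times $\ve^{-2}$. It creates a shear of size $\ve/d$, so the usual energy estimate allows growth by a factor $\exp(C/(\ve d))$. The Miles--Howard theorem is a statement about normal modes, and does not apply to a flow that is neither steady nor parallel. \textit{We prove that it nevertheless gives the right condition for the validity of \eqref{BO}.}

\subsection{The governing equations}
In $\Pi=\{(x,z):z>-1\}$ we consider, with $\bu=(u,w)$,
\begin{equation}\label{Euler}
\begin{gathered}
\partial_t\rho+\bu\cdot\nabla\rho=0,\qquad \dv\bu=0,\qquad w|_{z=-1}=0,\\
\rho(\partial_t\bu+\bu\cdot\nabla\bu+ge_2)+\nabla p=0 .
\end{gathered}
\end{equation}
We choose the unit of time so that $g=(1-\gamma)^{-1}$. The density at rest is $R(z/d)$, where $R$ is a fixed smooth nonincreasing function with $R=1$ on $(-\infty,0]$ and $R=\gamma$ on $[1,\infty)$. Set
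\begin{equation*}
U=g\Big(1-\frac{\gamma}{R}\Big),\qquad \beta=\frac12\int_0^1RU^2,\qquad \lambda=\frac{|R'|}{R^3},\qquad\lambda_0=\max\lambda .
\end{equation*}
The function $U$ is the velocity profile of the wave. It equals $1$ below the pycnocline and $0$ above it. The slow variables are $T=\ve^2t$ and $Y=\ve(x-t)$.

\subsection{Main results}
Fix any $T_0>0$ and a nonzero solution $A\in C^\infty([0,T_0];H^\infty(\R))$ of \eqref{BO} such that
\begin{equation}\label{decay}
|\partial_Y^jA(T,Y)|\le C_j\,\ell(Y)\quad\text{for all }j\geq0,\qquad \ell(Y)=\langle Y\rangle^{-5/4}.
\end{equation}
This holds for multi-solitons. It also holds for all Schwartz data, by interpolation, since $H^\infty\cap L^2(\langle Y\rangle^4dY)$ is preserved by \eqref{BO} for all times \cite{Ior,ABFS}. The pycnocline increases the wave speed by $\beta d$, so we put
$$A^d(T,Y)=A(T,Y-\beta dT/\ve).$$
For $d\lesssim\ve^2$ this shift is within the error bounds below.

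\begin{Def}[Richardson number]
The Richardson number of the wave is
\begin{equation*}
\mathrm{Ri}=\frac{1-\gamma}{\gamma^2\lambda_0}\cdot\frac{d}{\ve^2\sup_{T,Y}A^2}.
\end{equation*}
It is the infimum of $-g\rho_z/(\rho u_z^2)$ for $\rho=R(z/d)$ and $u=\ve AU(z/d)$. We write $\mathrm{Ri}_0$ for the same quantity with the supremum taken at $T=0$ only.
\end{Def}

The first result constructs the prepared data. It needs no stability condition.

\begin{thm}[Consistency]\label{T1}
Let $\delta>0$ and $s,n\in\mathbb N$. For $\ve$ small and $\delta\ve^2\le d\le\ve$ there is a smooth flow $(\rho^{\rm a},\bu^{\rm a})$ on $[0,T_0\ve^{-2}]$ that solves \eqref{Euler} up to a force $\br$ in the momentum equation, with $\sup_t\|\br\|_{H^{s+1}}\le\ve^n$. Moreover, there is a function $\zeta_0(T,Y)$ with
\begin{equation*}
\zeta_0|_{T=0}=A|_{T=0},\qquad \sup_T|\zeta_0-A^d|_{H^s(\R)}\le C\ve,
\end{equation*}
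such that $(\rho,\bu)=(\rho^{\rm a},\bu^{\rm a})$ satisfies, uniformly in $t,x,z$ and $d$,
\begin{equation}\label{shape}
\Big|\rho-R\Big(\frac{z-\ve\zeta_0}{d}\Big)\Big|\le C\ve,\qquad
\Big|\bu-\ve A^d\,U\Big(\frac{z-\ve\zeta_0}{d}\Big)e_1\Big|\le C\ve^2 .
\end{equation}
\end{thm}

We call the flow constructed in the proof the reference flow. We consider all initial data
\begin{equation}\label{data}
(\rho^{\rm a}(0)+\varrho_0,\ \bu^{\rm a}(0)+\bv_0),\qquad\|\varrho_0\|_{H^s}+\|\bv_0\|_{H^s}\le\ve^n,
\end{equation}
where $\bv_0$ is divergence free and tangent to the bottom.

\begin{thm}[Justification]\label{T2}
For each integer $s\ge3$ there is $m=m(s)$ with the following property. Let $\kappa>0$ and $n\ge m+2$. If $\ve$ is small, $d\le\ve$, and
\begin{equation}\label{MH}
\mathrm{Ri}\ge\tfrac14+\kappa,
\end{equation}
then \eqref{Euler} with data \eqref{data} has a solution on $[0,T_0\ve^{-2}]$ such that
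\begin{equation}\label{stab}
\sup_t\|(\rho-\rho^{\rm a},\bu-\bu^{\rm a})\|_{H^s(\Pi)}\le\ve^{n-m}.
\end{equation}
It is the only solution for which this difference lies in $C_tH^s\cap C^1_tH^{s-1}$. In particular, the exact solution satisfies \eqref{shape}.
\end{thm}

\begin{thm}[Sharpness]\label{T3}
There are $J_0=J_0(R)>0$ and $\theta=\theta(\gamma)\in(0,\frac18)$ with the following property. Let $s\geq3$ and $d=\delta\ve^2$ with $\delta>0$ fixed. Assume that either
\begin{enumerate}
\item[(i)] $\mathrm{Ri}_0<J_0$, or
\item[(ii)] $\mathrm{Ri}_0<\frac14$ and $\lambda=\lambda_0$ on $[\theta,1-\theta]$.
\end{enumerate}
Then for every $m$, all large $n$ and all small $\ve$, there are data \eqref{data} whose solution satisfies $\|\bu-\bu^{\rm a}\|_{L^2}>\ve^{n-m}$ at a time $t=O(\ve|\log\ve|)$.
\end{thm}

\begin{remark}
Since $\lambda=\frac12(R^{-2})'$, the profiles in (ii) are those for which $R^{-2}$ is affine away from the edges of the pycnocline. They exist for every $\gamma$. For these profiles and a BO soliton, Theorems \ref{T2} and \ref{T3} leave out only the case $\mathrm{Ri}=\frac14$. As the affine part fills $[0,1]$, the critical amplitude tends to $(8dH/(1+\gamma))^{1/2}$. As $\gamma\to1$ this is the value $2\sqrt{dH}$ predicted in \cite{BG}.
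\end{remark}

\begin{remark}
The time $T_0$ and the size of $A$ are arbitrary. The perturbations in \eqref{data} may have vorticity and any wavelength. They must, however, be polynomially small, so our data are prepared to higher order than those of \cite{Pau}. Theorem \ref{T3} is the negation of the stability estimate \eqref{stab}. It does not describe the flow after the instability has saturated.
\end{remark}

\subsubsection{Strategy and outline of the proofs}
Theorem \ref{T1} is proved in Section \ref{S2}. In Section \ref{S3} we linearize about the reference flow, using the Lagrangian displacement as in \cite{FR}. The main task is to bound the linearized flow by a power of $\ve^{-1}$.

Perturbations of bounded horizontal frequency are treated in Section \ref{S4}. They drift backwards relative to the wave. A monotone weight, as in \cite{Kato,Ali}, turns this drift into a local smoothing estimate that absorbs the shear.

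High frequencies are treated in Section \ref{S5}. Howard's proof \cite{How} multiplies a normal mode of speed $c$ by $(u-c)^{-1/2}$. We read this factor as a half-integration along particle paths, which makes sense for any flow. The resulting energy is positive precisely when the Richardson number exceeds $\frac14$. For Couette flow a related energy, defined by a spatial Fourier multiplier, was found in \cite{BCD}.

Theorem \ref{T2} follows in Section \ref{S6} from a fixed point in Lagrangian variables, where no derivative is lost \cite{EM}. Theorem \ref{T3} is proved in Section \ref{S7}. We perturb a singular neutral mode of the type studied in \cite{Mil}, and then build a wave packet to high order, in the spirit of \cite{Gre}.

\subsection{Definitions and notation}
Constants do not depend on $\ve$ or $d$, and we always have $\delta\ve^2\le d\le\ve$. Note that \eqref{MH} implies such a lower bound. From now on $A$ stands for $A^d$, which also satisfies \eqref{decay}.

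The symbol $\cO$ denotes any \emph{slow} function or matrix, meaning that $|\partial_{t,x}^\alpha\cO|\le C_\alpha\ve^{|\alpha|}$ for all $\alpha$, in the coordinates $(t,x,b)$ introduced next.

\subsubsection{Material coordinates}
Let $Z(t,x,b)$ and $\Psi(t,x,b)$ be defined for $b\geq-1$, with $Z=-1$ and $\Psi=0$ at $b=-1$, and with
\begin{equation*}
h=Z_b>0,\qquad Z_t=\Psi_x .
\end{equation*}
At the point $(x,Z)$ put $\rho=R(b/d)$, $u=-\Psi_b/h$ and $w=\Psi_x+uZ_x$. Then the first line of \eqref{Euler} holds. The derivatives $\partial_t,\partial_x$ are taken at fixed $b$. We write $\nabla_0=(\partial_x,\partial_b)$ and $\np=(-\partial_b,\partial_x)$, while $\nabla$ is the physical gradient. The material derivative is $D_t=\partial_t+u\partial_x$, and
\begin{equation*}
\Dd:=D_t+u_x=hD_th^{-1},\qquad\partial_xD_t=\Dd\partial_x .
\end{equation*}
Thus $E=h^{-1}\partial_x$ commutes with $D_t$. Let $\bt=(1,Z_x)$ and $\bn=(-Z_x,1)$. For a vector $\bv$ set
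\begin{equation*}
\bv^\sharp=(hv_1,\bv\cdot\bn),\qquad
\bv^\flat=(\bv\cdot\bt,hv_2)=\G\bv^\sharp,\qquad
\G=\begin{pmatrix}(1+Z_x^2)/h&Z_x\\Z_x&h\end{pmatrix}.
\end{equation*}
Then $(\nabla q)^\flat=\nabla_0q$. The field $\bv$ is divergence free and tangent to the bottom if and only if $\bv^\sharp=\np\phi$ with $\phi|_{b=-1}=0$. All stream functions below vanish at $b=-1$.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\rho\,dx\,db)$. The orthogonal projection onto the fields $\np\phi$ is $\PP_0$. Its kernel consists of the fields $\rho^{-1}\nabla_0q$. Finally, $U$ stands for $U(b/d)$, and $N=(-g\rho_b/\rho)^{1/2}$ is the buoyancy frequency. It is supported in $[0,d]$, and
\begin{equation}\label{N}
N\le C\ve^{-1},\qquad\int\rho N^2\,db=1,\qquad U_b=-\gamma N^2/\rho .
\end{equation}

\section{Proof of Theorem \ref{T1}}\label{S2}

We prove the theorem together with the following description of the reference flow.

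\begin{prop}\label{ref}
The reference flow is given in material coordinates, and
\begin{gather}
u=\ve AU+\ve^2\cO,\qquad h=1+\ve AU+\ve^2\cO,\qquad (Z_x,w)=\ve^2\cO,\label{ref1}\\
u_b=N\sigma+\ve^3\cO,\qquad\sigma=\ve N\big(-\gamma A/\rho+\ve\cO\big).\label{ref2}
\end{gather}
The derivatives of order $j$ of $\bu$ and $\nabla_0Z$ are $O(\ve^{-2j})$.
\end{prop}

\begin{proof}
\step1 \textit{A class of profiles.}
Let $|f|_j(b)$ be the norm of $f(\cdot,\cdot,b)$ in $H^j([0,T_0]\times\R_Y)$. Let $\cA$ be the algebra of families $f$, indexed by $(\ve,d)$, such that for all $i,j$
\begin{equation*}
|(d\partial_b)^if|_j\ \text{is bounded in }L^2\cap L^\infty(db),\qquad|f_b|_j\le C_j(N^2+\ve).
\end{equation*}
It is stable under multiplication by smooth functions of $\rho$. Functions of $(T,Y)$ alone are measured in $H^\infty$. We call a map \emph{regular} if it and all its differentials send bounded families to bounded families.

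The projection $\PP_0$ preserves $\cA$. Indeed, if $\PP_0F=\np\phi$, then
\begin{equation}\label{curl}
\partial_b\big(\rho(F_1+\phi_b)\big)=\ve\rho\,\partial_Y(F_2-\phi_x),\qquad\partial_b\phi_x=\ve\partial_Y\phi_b .
\end{equation}
The $L^2$ bounds on $\nabla_0\phi$ are clear. By \eqref{curl}, $\rho(F_1+\phi_b)$ and $\phi_x$ are bounded in $H^1(db)\subset L^\infty(db)$. The other bounds follow from \eqref{curl} and its derivatives.

Suppose that $F=fe_1$ with $f\in\cA$ supported in $b\le d$. Let $k$ be the frequency dual to $x$. Then $\hat\phi=\hat\phi(d)e^{-|k|(b-d)}$ for $b\ge d$, and
\begin{equation}\label{int}
\rho(\hat f+\hat\phi_b)=-\gamma|k|\hat\phi(d)-k^2\int_b^d\rho\hat\phi\qquad(b\le d).
\end{equation}
Each factor $k$ is $\ve$ times a derivative in $Y$. Hence
\begin{equation}\label{Pf}
\PP_0(fe_1)=fe_1+\ve f',\qquad|f'|_j\le C_j,\qquad|\partial_bf'_1|_j\le C_j(N^2+\ve).
\end{equation}

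For $\bz=\np\zeta$ put $\tr\bz=\zeta|_{b=0}=-\int_{-1}^0z_1\,db$. For $B=B(T,Y)$ put $\sE_0B=-\PP_0(BUe_1)$. By \eqref{int} and $d\le\ve$,
\begin{equation}\label{trE}
\tr\sE_0B=B-\ve\gamma|\mathrm D|B+O(\ve^2).
\end{equation}
Define
$$\sE B=\sE_0B+\np\Big((B-\tr\sE_0B)\,e^{-\ve b}\int_{-1}^bU\Big).$$
Then $\tr\sE B=B$ and $(\sE-\sE_0)B\in\ve\cA$.

\step2 \textit{The equations in conservation form.}
Write $Z=b+\ve\zeta$, $\Psi=\ve\psi$, $\bz=\np\zeta$ and $\bs=\np\psi$. Thus $h=1-\ve z_1$, $Z_x=\ve z_2$ and $\bu^\flat=\ve\G\bs$. Using $D_tZ=w$ one finds
\begin{equation*}
(D_t\bu)^\flat=\partial_t\bu^\flat+\ve^2\partial_xQ,\qquad Q=\ve^{-2}\big(u\bu^\flat-\tfrac12|\bu|^2e_1\big).
\end{equation*}
Up to a gradient, $g\rho\nabla_0Z$ equals $\ve I_xe_1$, where $I=-g\int_b^\infty\rho_b\zeta$. Put $\mathcal G\bz=-\PP_0(\rho^{-1}Ie_1)$ and $\bm=\PP_0\G\bs$. Then \eqref{Euler} is equivalent to
\begin{equation}\label{cons}
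(\ve\partial_T-\partial_Y)\bz=\partial_Y\bs,\qquad(\ve\partial_T-\partial_Y)\bm=\partial_Y(\mathcal G\bz-\ve\PP_0Q).
\end{equation}
Since $\zeta-\tr\bz=O(d)$ on $[0,d]$, the map $d^{-1}(\mathcal G-\sE_0\tr)$ is regular.

We take $\sy=(\bz,\bm)$ as the unknown and set $\bs=\sum_{j<l}(\PP_0(1-\G))^j\bm$ with $l$ large. Then $\PP_0\G\bs-\bm\in\ve^l\cA$. System \eqref{cons} takes the form
\begin{equation}\label{abs}
\ve\sy_T-(1+\mathsf L)\sy_Y=\ve\partial_Y\cQ(\sy),\qquad\mathsf L\sy=(\bm,\sE\tr\bz),
\end{equation}
with the regular map
$$\cQ=\big(\ve^{-1}(\bs-\bm),\ \ve^{-1}(\mathcal G-\sE\tr)\bz-\PP_0Q\big).$$

Let $\iota B=(\sE B,-\sE B)$ and $\mathsf p\sy=\frac12\tr(\bz-\bm)$. Then $\mathsf p\iota=1$, $(1+\mathsf L)\iota=0$ and $\mathsf p(1+\mathsf L)=0$. We compute $\mathsf p\cQ(\iota B)$ up to $\ve$ times a regular map. By \eqref{Pf} we may take $\bs=-\bz=BUe_1$ in the quadratic terms. This gives
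$$\ve^{-1}\tr(\bs-\bm)\simeq-B^2,\qquad-\tr\PP_0Q\simeq\tfrac12B^2 .$$
Also, up to $O(\ve d)$,
$$\tr(\mathcal G-\sE_0\tr)\sE B\simeq g\int_0^d(\rho-\gamma)BU\,db=2\beta dB.$$
Together with \eqref{trE}, this yields
\begin{equation*}
\mathsf p\cQ(\iota B)\simeq\mathcal F(B):=\tfrac\gamma2|\mathrm D|B-\tfrac34B^2-\tfrac{\beta d}{\ve}B .
\end{equation*}
The shifted BO solution satisfies $A_T=\partial_Y\mathcal F(A)$.

\step3 \textit{Iteration.}
For $c\in\{1,2\}$ the equation $\ve y_T-cy_Y=f_Y$ has a solution operator that is bounded on $H^\infty$, uniformly in $\ve$. To construct it, extend $f$ to compact support in $T$ and write $y=-f/c+y'$. Then solve $y'_T-\ve^{-1}cy'_Y=f_T/c$ with $y'=0$ in the past. This equation commutes with $\partial_T$ and $\partial_Y$, and its flow is unitary.

The kernel of $\mathsf p$ is the direct sum of $\{(\sE B,\sE B)\}$, where $\mathsf L=1$, and of $\ker\tr\times\ker\tr$, where $\mathsf L\sy=(\bm,0)$. So there is a regular linear map $\mathcal T$ on $\ker\mathsf p$ with $(\ve\partial_T-(1+\mathsf L)\partial_Y)\mathcal T=\partial_Y$.

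Write $\sy=\iota(A+\ve B)+\ve\sy'$ with $\mathsf p\sy'=0$. Then \eqref{abs} holds if
\begin{equation*}
\sy'=\mathcal T(1-\iota\mathsf p)\cQ(\sy),\qquad
B_T-\partial_Y\big(\mathcal F'(A)B\big)=\partial_Y\big(\mathcal F_1(\ve B,\sy')-\tfrac34\ve B^2\big),
\end{equation*}
where $\mathcal F_1=\ve^{-1}(\mathsf p\cQ(\sy)-\mathcal F(A+\ve B))$ is regular. The left side of the second equation is the linearized BO operator, which is solvable in $H^\infty$ by the usual energy estimate.

Start from $(B,\sy')=0$. Update $\sy'$ by the first equation. Then update $B$ by the second, with the new $\sy'$ and the old $B$ on the right, and with $B=-\tr\bz'$ at $T=0$. The old values always appear multiplied by $\ve$, so successive differences gain a factor $\ve$ in $\cA$. After finitely many steps, \eqref{abs} holds with $\cQ$ changed by an element of $\ve^l\cA$. We absorb the first component of this error into $\bs$. Then $Z_t=\Psi_x$ holds exactly, and $\br^\flat\in\ve^l\cA$. Passing to $H^{s+1}(\Pi)$ costs a fixed power of $\ve$, so $\|\br\|_{H^{s+1}}\le\ve^n$ for $l$ large.

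Set $\zeta_0=\tr\bz$. Since $\bz-\sE_0A$ and $\bs+\sE_0A$ lie in $\ve\cA$, \eqref{Pf} gives \eqref{ref1}. As $Z-\ve\zeta_0=b(1+O(\ve))$, we obtain \eqref{shape}. It also gives $u_b=\ve AU_b+\ve^2(N^2+\ve)\cO$, which is \eqref{ref2}. The derivative bounds follow from the definition of $\cA$.
\end{proof}

\section{Linearization of the Euler equations}\label{S3}

From now on $(\rho,\bu)$ is the reference flow and $\ba=D_t\bu+ge_2$, so that $\rho\ba+\nabla p=\br$. The linearized equation for a displacement $\xi$ of the particles is
\begin{equation}\label{lin}
\mathcal L\xi+\nabla q=\mathbf F,\qquad\dv\xi=0,\qquad\xi_2|_{z=-1}=0,
\end{equation}
where $\mathcal L\xi=\rho D_t^2\xi-\xi\cdot\nabla(\rho\ba)$. The velocity perturbation $\bv=D_t\xi-\xi\cdot\nabla\bu$ is divergence free and tangent to the bottom, and
\begin{equation}\label{lin2}
\mathcal L\xi=\rho(D_t\bv+\bv\cdot\nabla\bu)-(\xi\cdot\nabla\rho)\ba .
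\end{equation}
Write $\bv^\sharp=\np\phi$ and $\eta=\xi\cdot\bn$. Our good unknowns are
\begin{equation*}
\vt=N\eta,\qquad V=(\bv+h^{-1}\sigma\vt\,\bt)^\flat,\qquad f=(\vt,V).
\end{equation*}

\begin{lemma}\label{good}
With $F=\rho^{-1}\mathbf F^\flat$, one has
\begin{equation}\label{L}
\begin{cases}
\Dd\vt=N\phi_x,\\
\Dd V+\rho^{-1}\nabla_0q+N\vt e_2=\ve^2\cO f+F,\\
\G^{-1}V=\np\phi+\sigma\vt e_1 .
\end{cases}
\end{equation}
Every solution of \eqref{L} satisfies
\begin{gather}
\np D_t\phi+\rho^{-1}\G^{-1}\nabla_0q=(1+N)\cO f+\G^{-1}F,\label{hodge}\\
\|D_tf\|+\|\nabla_0q\|\le C\ve^{-1}\|f\|+C\|F\|.\label{crude}
\end{gather}
\end{lemma}

\begin{proof}
We have $\nabla b=\bn/h$ and $D_t(\xi\cdot\nabla b)=\bv\cdot\nabla b$. Hence $\Dd\eta=\phi_x$, which is the first equation. The third is the definition of $V$.

Next, $\bu_b=u_b\bt+(D_th)e_2$, so $\bv\cdot\nabla\bu=h^{-1}N\sigma\phi_x\bt+\ve^2\cO\bv$. With $\bv'=\bv+h^{-1}\sigma\vt\bt$, formula \eqref{lin2} gives
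\begin{equation*}
D_t\bv'+\rho^{-1}\nabla q+h^{-1}\vt\,\mathbf c=\ve^2\cO f+\rho^{-1}\mathbf F,\qquad\mathbf c=g^{-1}N\ba-D_t(\sigma\bt).
\end{equation*}
On $[0,d]$ we have $Z_x=\int_{-1}^bh_x=\ve^2A_Y+\ve^3\cO$ and $D_tu=-\ve^2A_YU+\ve^3\cO$. Also $D_t\sigma=\ve^2N\gamma A_Y/\rho+\ve^3N\cO$. Since $g-U=g\gamma/\rho$, the leading terms of $\mathbf c\cdot\bt$ cancel, and
$$h^{-1}\mathbf c^\flat=Ne_2+\ve^3N\cO=Ne_2+\ve^2\cO .$$
As $(D_t\bv')^\flat=\Dd V+\ve^2\cO V$, the second equation follows.

The identity $\np D_t\phi=D_t\np\phi+\phi_x\np u$ now gives \eqref{hodge}. The two terms on its left side are orthogonal for the weight $\rho\G$. With \eqref{N} this gives \eqref{crude}.
\end{proof}

The next two sections prove the central estimate of the paper. Suprema are over $[0,T_0\ve^{-2}]$.

\begin{prop}\label{main}
Assume \eqref{MH}. There is an absolute constant $C_0$ such that, for $\ve$ small, every solution of \eqref{L} that comes from an $H^\infty$ solution of \eqref{lin} vanishing near $t=0$ satisfies
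$$\sup\|f\|\le C\ve^{-C_0}\sup\|F\|.$$
\end{prop}

\section{Low frequencies}\label{S4}

A \emph{cutoff} is a Fourier multiplier in $x$ with an even symbol in $C_c^\infty(\R;[0,1])$ that does not depend on $\ve$. We write $P\prec P'$ if $P'=1$ near the support of $P$. Condition \eqref{MH} is not used in this section.

\begin{prop}\label{low}
For every cutoff $P$, the solutions in Proposition \ref{main} satisfy
$$\sup\|P\nabla_0q\|\le C\ve^{-3}\sup\|F\|+O(\ve^\infty)\sup\|f\|.$$
\end{prop}

\begin{proof}
\step1 \textit{Operators.}
A multiplier in $x$, with symbol $\sB(k)$ acting on $L^2(\rho\,db)$, is \emph{admissible} if $\|\sB(k)\|+\|k\sB'(k)\|\le C\langle k\rangle^C$. The projection $\PP_0$ is admissible, because the range of $\PP_0(k)$ is the image of the range of $\PP_0(k_0)$ under $\mathrm{diag}(1,k/k_0)$.

Let $\cR$ denote any finite sum of products of admissible multipliers and slow functions. Let $\cR_A$ denote any operator $\sum\sB_1A\sB_2+\ve\cR$ with $\sB_i$ admissible. Taylor's formula, applied in the kernel of a cutoff, shows that for $P\prec P'$
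\begin{equation}\label{pl}
P\cR=O(1),\qquad[P,\cR]=O(\ve),\qquad P\cR(1-P')=O(\ve^\infty)
\end{equation}
as operators on $L^2$. We also use the following consequence of Young's inequality on the Fourier side. If $a=a(Y)\in H^\infty$ and a symbol $\sB$ is H\"older continuous with exponent $\nu\le1$, then $[\sB,a]=O(\ve^\nu)$.

Define $\sS\bm=N\phi'$, where $\PP_0\bm=\np\phi'$. This multiplier is admissible by \eqref{N}. For $0\le b\le d$, splitting the integral at $b$ gives
\begin{equation*}
\int\rho\big(|\hat\phi'_b|^2+k^2|\hat\phi'|^2\big)\ge\frac{|\hat\phi'(b)|^2}{c(k)^2},\qquad\frac1{c(k)^2}:=\frac{1}{1+d/\gamma}+\gamma|k| .
\end{equation*}
Hence $\|\sS(k)\|\le c(k)$. By duality, $\PP_0(N\vt e_2)=-\partial_x\sS^*\vt$.

\step2 \textit{Reduction.}
Fix $\chi_0\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and put $\mathsf J\vt=\chi_0(b)\int_{-1}^bN\vt$. By \eqref{N}, the operators $N\mathsf J$ and $\vt\mapsto N\vt e_1+\np\mathsf J\vt$ are admissible. By \eqref{ref2}, $\sigma\vt=\ve N\vt'$ with $\vt'=\cR_A\vt$. Put $\phi'=\phi-\ve\mathsf J\vt'$. Since $\G=1+\ve\cR_A$, the third equation of \eqref{L} becomes $V=\np\phi'+\ve\cR_Af$.

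Let $\bm=\PP_0V$ and $y=(\vt,\bm)$. It follows that
\begin{equation}\label{fy}
f=y+\ve\cR_Af,\qquad N\phi=\sS\bm+\ve\cR_Af .
\end{equation}
Apply $\PP_0$ to the second equation of \eqref{L}, and iterate the first identity in \eqref{fy}. For any $l$ we obtain
\begin{equation*}
y_t=\partial_x\mathcal Cy+\ve\partial_x\cR_Ay+\ve^2\cR y+\ve^l\cR f+(0,\PP_0F),\qquad
\mathcal C=\begin{pmatrix}0&\sS\\\sS^*&0\end{pmatrix}.
\end{equation*}
Choose cutoffs $P_0\prec P_1\prec\cdots$ and put $y_j=P_jy$. We use \eqref{pl} and the expansion $[P_j,A]=-i\ve(\partial_kP_j)A_Y+O(\ve^2)$. This gives
\begin{equation}\label{yj}
\partial_ty_j=\partial_x\mathcal Cy_j+\ve\sum\partial_x\sB_1A\sB_2y_j+\ve^2\sum\partial_x\sB_3A_Y\sB_4y_{j+1}+F_j,
\end{equation}
where the $\sB_i$ are admissible with compact support, and
$$\|F_j\|\le C\big(\ve^2\|y_j\|+\ve^3\|y_{j+1}\|+\ve^l\|f\|+\|F\|\big).$$

\step3 \textit{Local smoothing.}
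For $\Lambda\ge1$ let
$$\varphi=\exp\Big(\Lambda\int_{-\infty}^Y\ell\Big),\qquad\chi=(\ell\varphi)^{1/2},$$
and let $\Theta$ be the multiplier with symbol $\min(|k|,1)^{1/2}$. Then $1\le\varphi\le C_\Lambda$ and $\varphi_x=-\varphi_t=\Lambda\ve\chi^2$. Constants without the subscript $\Lambda$ do not depend on $\Lambda$. We claim that
\begin{equation}\label{smooth}
\tfrac12\langle\varphi_ty_j,y_j\rangle+\langle\partial_x\mathcal Cy_j,\varphi y_j\rangle\le-c\Lambda\ve\|\Theta\chi y_j\|^2+C_\Lambda\ve^2\|y_j\|^2 .
\end{equation}
Write $y_j=(\vt,\bm)$ for the moment. The field $\partial_x\sS^*\vt+N\vt e_2$ lies in $\ker\PP_0$, so it equals $\rho^{-1}\nabla_0(\rho(\sS^*\vt)_1)$. Also $\partial_x\sS\bm=Nm_2$. After an integration by parts, the left side of \eqref{smooth} equals
\begin{equation}\label{flux}
-\Lambda\ve\big(\tfrac12\|\chi y_j\|^2+\langle\chi(\sS^*\vt)_1,\chi m_1\rangle\big).
\end{equation}

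Let $\sS_-\vt$ and $\sS_+\vt$ be the restrictions of $(\sS^*P_{j+1}\vt)_1$ to $b<d$ and $b>d$. The stream function $\psi$ of $\sS^*\vt$ solves
$$-(\rho\hat\psi_b)_b+k^2\rho\hat\psi=\rho N\hat\vt\ \text{ on }(-1,d),\qquad\hat\psi_b+|k|\hat\psi=0\ \text{ at }b=d,$$
and $\hat\psi=\hat\psi(d)e^{-|k|(b-d)}$ above. So the symbol of $\sS_-$ is Lipschitz, and that of $\sS_+$ is H\"older with exponent $\frac12$. Moving $\chi$ through $\sS_\pm$ in the bracket of \eqref{flux} therefore costs at most
\begin{equation}\label{cost}
C_\Lambda\ve\|y_j\|^2+C_\Lambda\ve^{1/2}\|y_j\|\,\|\chi m_1\|_{L^2(b>d)} .
\end{equation}
For $b>d$ the two components of $\sS^*(k)\hat\vt$ have the same modulus. Hence
$$\|\sS_-\hat\vt\|^2+2\|\sS_+\hat\vt\|^2\le c(k)^2\|\hat\vt\|^2 .$$
By the Cauchy--Schwarz inequality, for every $k$ and every $\hat y=(\hat\vt,\hat\bm)$,
\begin{align*}
\tfrac12\|\hat y\|^2-|\langle(\sS_-+\sS_+)\hat\vt,\hat m_1\rangle|
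&\ge\tfrac{1-c(k)}2\|\hat y\|^2+\tfrac{c(k)}4\|\hat m_1\|^2_{L^2(b>d)}\\
&\ge\big(c\min(|k|,1)-C\ve\big)\|\hat y\|^2+c\|\hat m_1\|^2_{L^2(b>d)} .
\end{align*}
Apply this to the Fourier transform of $\chi y_j$. The last term absorbs the second term of \eqref{cost}, and \eqref{smooth} follows.

\step4 \textit{Conclusion.}
Put $[y]=\|\Theta\chi y\|+C_\Lambda\ve^{1/2}\|y\|$. For $a=A$ or $A_Y$ we claim that
\begin{equation}\label{bil}
|\langle\partial_x\sB_1a\sB_2y,\varphi y'\rangle|\le C[y][y'].
\end{equation}
The symbols $k\sB_1$ and $k\sB_1\sB_2$ are Lipschitz. So, up to $C_\Lambda\ve\|y\|\|y'\|$, the left side is
$$|\langle\partial_x\sB_1\sB_2\chi y,(a/\ell)\chi y'\rangle|\le C\|\Theta\chi y\|\,\|\Theta(a/\ell)\chi y'\|.$$
By \eqref{decay}, $a/\ell$ is bounded and its $x$-derivative is $O(\ve)$. The kernel of $\Theta-1$ is $O(\langle x\rangle^{-3/2})$. Thus $[\Theta,a/\ell]=O(\ve^{1/2})$, which proves \eqref{bil}.

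Now pair \eqref{yj} with $\varphi y_j$, and fix $\Lambda$ so large that \eqref{smooth} absorbs the terms $\ve\|\Theta\chi y_j\|^2$ coming from \eqref{bil}. We get
\begin{equation*}
\frac{d}{dt}\langle\varphi y_j,y_j\rangle\le C\ve^2\|y_j\|^2+C\ve^3\|y_{j+1}\|^2+C\ve^{-2}\big(\|F\|+\ve^l\|f\|\big)^2 .
\end{equation*}
By Gr\"onwall's inequality,
$$\sup\|y_j\|\le C\ve^{1/2}\sup\|y_{j+1}\|+C\ve^{-2}\sup(\|F\|+\ve^l\|f\|).$$
Iterating in $j$ and using \eqref{fy} and \eqref{pl}, we find for every cutoff $P'$
$$\sup\|P'f\|\le C\ve^{-2}\sup\|F\|+O(\ve^\infty)\sup\|f\|.$$
Finally, applying $1-\PP_0$ to \eqref{hodge} gives $\nabla_0q=\ve^{-1}\cR f+\cR F+\ve\cR\nabla_0q$. Iterate this identity, and use \eqref{pl} and \eqref{crude}.
\end{proof}

\section{The Miles--Howard estimate}\label{S5}

\subsection{Half-integration along particle paths}
Parametrize each particle path by $\tau=\ve t$, so that $D_t=\ve\partial_\tau$. On functions vanishing near $\tau=0$, define
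\begin{equation*}
M=(1+\partial_\tau)^{-1/2},\qquad M\fg(\tau)=\int_0^\tau\frac{e^{\tau'-\tau}}{\sqrt{\pi(\tau-\tau')}}\,\fg(\tau')\,d\tau' .
\end{equation*}
Let $M^\dagger=hMh^{-1}$. It commutes with $\Dd$, and $\partial_xM=M^\dagger\partial_x$. For a smooth function $a$ with $\dot a=\partial_\tau a$,
\begin{equation}\label{conj}
(MaM^{-1}-a)\fg(\tau)=-\frac1\pi\int_0^\tau e^{\tau'-\tau}\int_0^1\dot a\big(\tau'+r(\tau-\tau')\big)\sqrt{\frac{1-r}{r}}\,dr\ \fg(\tau')\,d\tau' .
\end{equation}
To see this, write $M^{-1}=M(1+\partial_\tau)$. The kernel of $MaM$ is
$$\frac{e^{\tau'-\tau}}\pi\int_0^1a\big(\tau'+r(\tau-\tau')\big)\frac{dr}{\sqrt{r(1-r)}},$$
and one integrates by parts in $\tau'$. On the diagonal, the kernel in \eqref{conj} equals $-\frac12\dot a$.

Let $\cV^{-1}$ denote any operator $\fg\mapsto\int_0^\tau\mathsf k(\tau,\tau')\fg(\tau')d\tau'$ such that every derivative of $\mathsf k$ is $O(\langle\tau-\tau'\rangle^{-j})$ for all $j$, uniformly over the paths. Let $\cV^0$ denote the sum of such an operator and a multiplication by a function with bounded $\tau$-derivatives. Orders add under composition. Composing $\cV^{-1}$ with $\partial_\tau$ on either side gives $\mathsf k(\tau,\tau)+\cV^{-1}$.

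Put $\varpi=\ell(Y)+\ve$. Along a path $\dot Y=u-1$. Hence $|\partial_\tau^j\varpi|\le C_j\varpi$ and $\varpi(\tau')\le C\langle\tau-\tau'\rangle^2\varpi(\tau)$, so that $\cV^j\varpi=\varpi\cV^j$. By \eqref{decay} and \eqref{ref2},
\begin{equation}\label{sig}
\sigma=\varpi\cO,\qquad|\sigma|\le\mathrm{Ri}^{-1/2}+C\ve .
\end{equation}
Formula \eqref{conj} therefore gives
\begin{equation}\label{com}
\begin{gathered}
M\sigma M^{-1}=\sigma+\varpi\cV^{-1},\qquad M\G^{-1}M^{-1}=\G^{-1}+\ve\cV^{-1},\\
(M^\dagger M^{-1})^{\pm1}=1+\ve\cV^{-1}.
\end{gathered}
\end{equation}

The decisive commutator is the one with $\partial_b$. Let $\Gamma$ solve $D_t\Gamma=-hu_b$. Then $\partial_b-\Gamma E$ and $E$ commute with $D_t$, and hence with $M$. So
\begin{equation}\label{Kdef}
M\partial_b=(\partial_b+\mathcal K\partial_x)M,\qquad\mathcal K=(M\Gamma M^{-1}-\Gamma)h^{-1}.
\end{equation}
By \eqref{conj} and \eqref{ref2},
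\begin{equation}\label{K}
\mathcal K=\ve^{-1}N\mathcal K_1+\ve^2\cV^{-1},\qquad\ve^{-1}\mathcal K_1\Dd=\tfrac12\sigma+\varpi\cV^{-1},
\end{equation}
where $\mathcal K_1$ is of class $\varpi\cV^{-1}$ and its kernel equals $\frac12\sigma$ on the diagonal.

\subsection{Proof of Proposition \ref{main}}
Let $K\ge1$ be a constant to be chosen. Take cutoffs $P'\prec P$, where $P'$ is the dilate by $K$ of a fixed cutoff equal to $1$ on $[-1,1]$. System \eqref{L} still holds with $q$ and $F$ replaced by
$$q'=(1-P)q\in L^2,\qquad F'=F-\rho^{-1}P\nabla_0q .$$

\step1 \textit{The conjugated system.}
Put
$$\tilde\vt=M^\dagger\vt,\quad\tilde V=(M^\dagger V_1,MV_2),\quad\tilde\phi=M\phi,\quad\tilde q=Mq',\quad\tilde f=(\tilde\vt,\tilde V).$$
By \eqref{com}, $Mf=(1+\ve\cV^{-1})\tilde f$. We claim that
\begin{equation}\label{T}
\begin{cases}
\Dd\tilde\vt=N\tilde\phi_x,\\
D_t\tilde V+\rho^{-1}\nabla_0\tilde q+N\big(\tilde\vt-\frac12\sigma\tilde V_1+\fg_1\big)e_2=\ve^2\cV^0\tilde f+\tilde F,\\
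\np\tilde\phi=\G^{-1}\tilde V-\frac12\sigma\tilde\vt e_1+\fg_2,
\end{cases}
\end{equation}
with $\fg_i=\varpi\cV^{-1}\tilde f$ and $\sup\|\tilde F\|\le C\ve^{-2}\sup\|F'\|$.

Applying $M^\dagger$ to the equations for $\vt$ and $V_1$ gives the first line, and
$$\rho^{-1}\tilde q_x=-\Dd\tilde V_1+\ve^2\cV^0\tilde f+M^\dagger F'_1 .$$
Apply $M$ to the equation for $V_2$. By \eqref{Kdef} the term $\rho^{-1}\mathcal K\tilde q_x$ appears. By the last display and \eqref{K}, it equals
$$-\tfrac12N\sigma\tilde V_1+N\varpi\cV^{-1}\tilde f+\ve^2\cV^0\tilde f+\mathcal KM^\dagger F'_1 .$$
Since $M\vt=\tilde\vt+\ve\cV^{-1}\tilde\vt$, this proves the second line.

For the third line, let $W=\G^{-1}V$. Then $\tilde\phi_x=M^\dagger W_2$ and
$$-\tilde\phi_b=MW_1-M\sigma\vt+\mathcal K\tilde\phi_x .$$
By \eqref{K} and the first line, $\mathcal K\tilde\phi_x=\frac12\sigma\tilde\vt+\varpi\cV^{-1}\tilde f$. We conclude with \eqref{com}.

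\step2 \textit{The energy identity.}
In \eqref{T} the shear is shared equally between two equations, and this makes its contribution an exact derivative. Multiply the second line by $\np\tilde\phi$. Use the third line in the term $D_t\tilde V\cdot\np\tilde\phi$, and the first line in the term containing $N$. We obtain
\begin{equation}\label{en}
D_t\big(\mathfrak e+\fg_1\tilde\vt+\fg_2\cdot\tilde V\big)+\rho^{-1}\nabla_0\tilde q\cdot\np\tilde\phi=\ve\varpi\sum(\cV^0\tilde f)(\cV^0\tilde f)+\tilde F\cdot\np\tilde\phi,
\end{equation}
where
$$\mathfrak e=\tfrac12\big(\tilde V\cdot\G^{-1}\tilde V-\sigma\tilde\vt\tilde V_1+\tilde\vt^2\big).$$
Here we used that $u_x$, $D_t\G$ and $D_t\sigma$ are $\ve\varpi\cO$, and that $D_t\fg_i=\ve\varpi\cV^0\tilde f$. By \eqref{MH} and \eqref{sig}, $|\sigma|\le2-c$. Therefore $\mathfrak e\ge c|\tilde f|^2$.

For $\Lambda\ge1$ put
\begin{equation*}
\varphi=\exp\Big(\Lambda\int_{-\infty}^Y\ell-\Lambda T\Big),\qquad\omega=(\varpi\varphi)^{1/2},\qquad\tn{\fg}^2=\ve\int_0^{T_0\ve^{-2}}\|\omega\fg\|^2dt .
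\end{equation*}
Then $\frac12\Lambda\ve\omega^2\le-D_t\varphi\le2\Lambda\ve\omega^2$ and $0\le\varphi_x\le\Lambda\ve\omega^2$. We need three bounds, with constants independent of $\Lambda$:
\begin{equation}\label{schur}
\tn{\cV^0\fg}+\Lambda\tn{\varpi\cV^{-1}\fg}+\sup\|\varphi^{1/2}\varpi\cV^{-1}\fg\|\le C\tn\fg .
\end{equation}
They can be checked path by path, since the flow preserves $h\,dx$ and $h\simeq1$. The weight $\varphi$ decreases along paths, so the first follows from Schur's test and the third from the Cauchy--Schwarz inequality. For the second, let $r=\tau-\tau'$. The kernel conjugated by $\omega$ is bounded by $C\mu e^{-c\mu\min(r,1)}\langle r\rangle^{-2}$, both with $\mu=\Lambda\varpi(\tau)$ and with $\mu=\Lambda\varpi(\tau')$. Its integral in $r$ is bounded independently of $\mu$, so Schur's test applies again.

Integrate \eqref{en} against $\varphi\rho\,dx\,db\,dt$. The pressure term becomes $\int\varphi_x\tilde q\,\tilde\phi_b$. At the final time the terms containing $\fg_i$ are controlled by $\mathfrak e$ and \eqref{schur}. We get
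\begin{equation}\label{E}
(c\Lambda-C)\tn{\tilde f}\le C\Lambda\tn{\tilde q}+C\ve^{-2}\tn{\tilde F},
\end{equation}
with $c$ and $C$ independent of $\Lambda$ and $K$.

\step3 \textit{The pressure is small at high frequency.}
As in the proof of \eqref{hodge}, system \eqref{T} implies
\begin{equation}\label{thodge}
\np D_t\tilde\phi+\mathsf A\nabla_0\tilde q=(1+N)\cV^0\tilde f+\G^{-1}\tilde F,\qquad\mathsf A=\rho^{-1}\G^{-1}.
\end{equation}
Fix $t$. Let $\psi\in H^1$ solve
$$-\nabla_0\cdot(\mathsf A\nabla_0\psi)+K\psi=\omega^2\tilde q,\qquad(\mathsf A\nabla_0\psi)_2|_{b=-1}=0 .$$
Write $\|\fg\|_-=\|\fg/\omega\|$. We have $|\omega_x|\le C_\Lambda\ve\omega$ and $\mathsf A_x=O(\ve^2)$. Test the equation with $\omega^{-2}\psi$, and its $x$-derivative with $\omega^{-2}\psi_x$. For $\ve$ small depending on $\Lambda$, this gives
\begin{equation*}
K\|\psi\|_-+K^{1/2}\|\nabla_0\psi\|_-+\|\nabla_0\psi_x\|_-+\|\partial_b(\mathsf A\nabla_0\psi)_2\|_-\le C\|\omega\tilde q\|,
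\end{equation*}
the last term being read from the equation. The functions $\psi_x$ and $(\mathsf A\nabla_0\psi)_2$ control $\nabla_0\psi$ pointwise. Apply to them the inequality $\sup_b|\fg|^2\le2|\fg|_{L^2_b}|\fg_b|_{L^2_b}$. By \eqref{N},
$$\|(1+N)\nabla_0\psi\|_-\le CK^{-1/4}\|\omega\tilde q\|.$$
Testing \eqref{thodge} with $\nabla_0\psi$ now yields
\begin{equation*}
c\|\omega\tilde q\|^2\le C\big(K^{-1/4}\|\omega\cV^0\tilde f\|+\|\omega\tilde F\|\big)\|\omega\tilde q\|+K\Big|\int\tilde q\psi\Big| .
\end{equation*}
The multiplier $k^{-2}(1-P')$ has a rapidly decreasing kernel with $L^1$ norm $CK^{-2}$. So $\|(1-P')\psi\|_-\le CK^{-2}\|\psi_{xx}\|_-$ for small $\ve$. The last term above is thus at most $CK^{-1}\|\omega\tilde q\|^2+C\|\omega P'\tilde q\|\|\omega\tilde q\|$. For $K$ large we conclude that
\begin{equation}\label{q}
\tn{\tilde q}\le CK^{-1/4}\tn{\tilde f}+C\tn{\tilde F}+C\tn{P'\tilde q}.
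\end{equation}

The last term is negligible. If $D_t\fg=0$ and $P_j\prec P_{j+1}$, then \eqref{pl} and $u=\ve\cO$ give
$$\frac d{dt}\|P_j\fg\|\le C\ve^2\|P_{j+1}\fg\|+O(\ve^\infty)\|\fg\|.$$
Insert $l$ nested cutoffs between $P'$ and $P$. The transport operator $\mathcal U$ from $\tau'$ to $\tau$ then satisfies $\|P'\mathcal U(1-P)\|\le C\ve^l\langle\tau-\tau'\rangle^l$. Integrating against the kernel of $M$, we get $\sup\|P'\tilde q\|=O(\ve^\infty)\sup\|\nabla_0q\|$.

\step4 \textit{Conclusion.}
Fix $K$ and $\Lambda$ so large that \eqref{q} can be absorbed in \eqref{E}. Then $\tn{\tilde f}\le C\ve^{-2}\tn{\tilde F}+O(\ve^\infty)\sup\|\nabla_0q\|$.

It remains to return to $f$. Let $\mathcal S=(1+\ve^2D_t)^{-1}$, and write
$$f=\mathcal S(1+\ve^{-1}D_t)M\,(Mf)+\ve^2\mathcal SD_tf .$$
In $L^2_{t,x,b}$ the first term is at most $C\ve^{-3}\|\tilde f\|_{L^2_{t,x,b}}$. By \eqref{crude}, the second is at most $C\ve\|f\|_{L^2_{t,x,b}}+C\|F\|_{L^2_{t,x,b}}$. So $f$ is controlled in $L^2_{t,x,b}$, and then uniformly in time by \eqref{crude} again. For an absolute constant $C_1$ we have shown that
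$$\sup\|f\|\le C\ve^{-C_1}\sup\big(\|F\|+\|P\nabla_0q\|\big)+O(\ve^\infty)\sup\|f\|.$$
Proposition \ref{low} completes the proof.\qed

\section{Proof of Theorem \ref{T2}}\label{S6}

Let $\|\cdot\|_j$ be the norm of $C_tH^j(\Pi)$. We write $a\preceq a'$ if $a\le C\ve^{-C'}a'$, where $C'$ depends only on the number of derivatives involved, and in particular not on $n$.

A particle path solves $\dot x=u(t,x,b)$, and $\partial x/\partial x_0=h(0)/h(t)\simeq1$. By variation of constants and Proposition \ref{ref}, all derivatives of the reference flow map $\Phi_t$ and of its inverse are $\preceq1$. Transport of functions and of vector fields therefore costs only a power of $\ve$ in $H^j$.

\begin{lemma}\label{Hs}
Assume \eqref{MH}. For $\mathbf F\in C_tH^j$, problem \eqref{lin} with zero data has a unique solution, and
$$\|(\xi,D_t\xi,D_t^2\xi,\nabla q)\|_j\preceq\|\mathbf F\|_j .$$
\end{lemma}

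\begin{proof}
The field $D_t\bv-\bv\cdot\nabla\bu$ is divergence free and tangent to the bottom. By \eqref{lin2}, so is
$$\rho^{-1}\big(\nabla q-(\xi\cdot\nabla\rho)\ba-\mathbf F\big)+2\bv\cdot\nabla\bu .$$
Elliptic regularity gives $\|\nabla q\|_{H^j}\preceq\|(\xi,\bv,\mathbf F)\|_{H^j}$. After composition with $\Phi_t$, the pair $(\xi,\bv)$ thus solves a linear ordinary differential equation in $H^j$. This gives existence and uniqueness. It remains to bound $\|(\xi,\bv)\|_j$. By approximation, we may take $\mathbf F$ smooth and zero near $t=0$.

For $j=0$, Proposition \ref{main} bounds $\bv$, and $\xi$ is recovered from $D_t\xi-\xi\cdot\nabla\bu=\bv$.

Assume the estimate for $j$. The vector field $E=-\nabla^\perp b$ is divergence free, tangent to the bottom, and commutes with $D_t$. So the Lie bracket $[E,\xi]$ solves \eqref{lin} with pressure $Eq$. Its source is $E\mathbf F$ plus a linear combination of $\xi,D_t\xi,D_t^2\xi$ and $\nabla q$. Hence $\|[E,\xi]\|_j\preceq\|\mathbf F\|_{j+1}$. Since $[E,\xi]=\nabla^\perp(\xi\cdot\nabla b)$, this bounds $\|\xi\cdot\nabla\rho\|_{j+1}$. Now \eqref{lin2} gives
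\begin{equation*}
D_t\curl\bv=-\bv\cdot\nabla\curl\bu-\nabla^\perp\rho^{-1}\cdot\nabla q+\curl\big(\rho^{-1}((\xi\cdot\nabla\rho)\ba+\mathbf F)\big),
\end{equation*}
and the right side is bounded in $H^j$. This controls $\|\curl\bv\|_j$, hence $\|\bv\|_{j+1}$, and then $\|\xi\|_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We look for the exact flow map in the form $(\mathrm{id}+\xi)\circ\Phi_t$, with $\xi(0)=0$, $D_t\xi(0)=\bv_0$ and $\xi_2|_{z=-1}=0$. At the point $\mathbf x+\xi(t,\mathbf x)$ the exact velocity is $\bu+D_t\xi$. The exact density there is $\rho+\varrho$, where $\varrho=\varrho_0\circ\Phi_t^{-1}$. The Euler equations say that $\det(I+\nabla\xi)=1$, and that $(\rho+\varrho)(I+\nabla\xi)^T(D_t^2\xi+\ba)$ is a gradient.

Let $\PP$ be the usual Leray projection, and put $\mathbf k=\br+\varrho(\ba+D_t^2\xi)$. Using $\rho\ba=\br-\nabla p$, the two conditions become
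\begin{equation}\label{NL}
\dv\xi=-\det\nabla\xi,\qquad\PP\mathcal L\xi=-\PP\big(\mathbf k+\xi\cdot\nabla\br+(\nabla\xi)^T(\rho D_t^2\xi+\mathbf k)\big).
\end{equation}
We use the norm $\|\xi\|_X=\sum_{i\le2}\|D_t^i\xi\|_s$. Neither nonlinearity loses a derivative.

For the second equation, the curl of $(\nabla\xi)^T\mathbf w=\sum w_i\nabla\xi_i$ is $\sum\nabla^\perp w_i\cdot\nabla\xi_i$. Since $H^{s-1}$ is an algebra,
$$\|\PP((\nabla\xi)^T\mathbf w)\|_{H^s}\le C\|\xi\|_{H^s}\|\mathbf w\|_{H^s}.$$

For the first equation, put $\mathcal N(\xi)=-(1-\PP)(\xi_2\nabla^\perp\xi_1)$. This field is curl free and tangent to the bottom, and its divergence is $-\det\nabla\xi$. Since $s\ge3$, the fields $D_t^i\mathcal N(\xi)$, $i\le2$, are $\preceq\|\xi\|_X^2$ in $L^2$. Commuting $D_t$ with $\dv$ and $\curl$, and applying the div--curl estimate successively for $i=0,1,2$, we get $\|\mathcal N(\xi)\|_X\preceq\|\xi\|_X^2$. The same bound holds for the associated bilinear map. Moreover, $\mathcal N(\xi)$ and $D_t\mathcal N(\xi)$ vanish at $t=0$.

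Write $\xi=t(\Phi_t)_*\bv_0+\mathcal N(\xi)+\xi'$. Then \eqref{NL} says that $\xi'$ solves \eqref{lin} with zero data and a source determined by $\xi$. By Lemma \ref{Hs}, this is a fixed point problem $\xi=\Xi(\xi)$, where for $\xi,\bar\xi$ in the unit ball of $X$
\begin{gather*}
\|\Xi(0)\|_X\preceq\ve^n,\\
\|\Xi(\xi)-\Xi(\bar\xi)\|_X\preceq\big(\ve^n+\|\xi\|_X+\|\bar\xi\|_X\big)\|\xi-\bar\xi\|_X .
\end{gather*}
If $n$ exceeds a constant depending only on $s$, there is a fixed point, and
\begin{equation}\label{fp}
\|\xi\|_X\preceq\ve^n,\qquad\|\xi-\Xi(0)\|_X\preceq\ve^{2n}.
\end{equation}
The map $\mathrm{id}+\xi$ is then an $H^s$ diffeomorphism of $\Pi$ close to the identity. Composing with its inverse gives a solution of \eqref{Euler} that satisfies \eqref{stab} for a suitable $m(s)$. Uniqueness follows from the usual $L^2$ estimate for the difference of two solutions. Finally, \eqref{shape} follows from $n-m\ge2$ and Sobolev embedding.
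\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S7}

We first study the parallel flow obtained by freezing the wave at one point. Its normal modes solve the Taylor--Goldstein equation
\begin{equation}\label{TG}
(RW^2\eta')'-k^2RW^2\eta-J\lambda_0R'\eta=0\quad\text{on }\R,\qquad W=R^{-1}-c,
\end{equation}
where $J$ is the minimal Richardson number of the frozen flow. We call $J$ \emph{unstable} if \eqref{TG} has a nonzero decaying solution for some $k>0$ and $c\notin\R$.

\begin{lemma}\label{spec}
Every small $J>0$ is unstable. There is $\theta(\gamma)\in(0,\frac18)$ such that, if $\lambda=\lambda_0$ on $[\theta,1-\theta]$, then every $J\in(\frac18,\frac14)$ is unstable.
\end{lemma}

\begin{proof}
\step1 \textit{Small $J$.}
Take $k=J^{1/2}$ and $\varsigma=RW^2\eta'/k$. Then
$$\eta'=k\varsigma/(RW^2),\qquad\varsigma'=k(RW^2+\lambda_0R')\eta .$$
The solution that decays at $-\infty$ has $\eta(0)=1$ and $\varsigma(0)=(1-c)^2$. It decays at $+\infty$ if $\varsigma(1)+\gamma(\gamma^{-1}-c)^2\eta(1)=0$. At $k=0$ this reads $(1-c)^2+\gamma(\gamma^{-1}-c)^2=0$. The roots are simple and nonreal, so they persist for small $k$.

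\step2 \textit{A singular neutral mode.}
Now let $J\in(\frac18,\frac14)$ and $\nu=(\frac14-J)^{1/2}$. Let $c=1/R(r_c)$ with $r_c\in[2\theta,1-2\theta]$. Define
\begin{equation*}
k_\pm(c)^2=\sup_\eta\frac{\int\big(J\lambda_0|R'|\eta^2-RW^2\eta'^2\big)}{\int RW^2\eta^2},
\end{equation*}
where the integrals are over $\pm(r-r_c)>0$, and $W\eta,W\eta'\in L^2$. In this step constants depend only on $\gamma$. Note that $\lambda_0\simeq1$, because $\int\lambda=\frac12(\gamma^{-2}-1)$.

Let $L=1-r_c$. Then $|W|\le CL$ for $r>r_c$, and $\int_{r_c}^1|R'|\ge L/C$. The test function $e^{-a(r-r_c)/L}$, with $a$ a small constant, gives $k_+\ge1/(C(1-r_c))$. Likewise $k_-\ge1/(Cr_c)$.

For an upper bound, note that $J\lambda_0|R'|=JRW'^2\le\frac14RW'^2$ on $[\theta,1-\theta]$. Suppose that $\eta$ is supported in this interval, and put $H=|W|^{1/2}\eta$. An integration by parts bounds the numerator by $-\int R|W|H'^2+C\int H^2$. Also
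$$\int H^2=-2\int(r-r_c)HH'\le C\Big(\int|W|H^2\Big)^{1/2}\Big(\int|W|H'^2\Big)^{1/2}.$$
So the quotient is at most $C$. Away from $r_c$, $|W|$ is bounded below. A partition of unity now shows that $k_\pm$ are bounded for fixed $\theta$. It also gives $k_+\le C$ for $r_c\le\frac12$ and $k_-\le C$ for $r_c\ge\frac12$. If $\theta$ is small, $k_+-k_-$ is therefore negative at $r_c=2\theta$ and positive at $r_c=1-2\theta$.

On $[\theta,1-\theta]$ the profile is analytic, and $W=0$ is a regular singular point of \eqref{TG} with exponents $-\frac12\pm\nu$. The solutions that equal $e^{\mp kr}$ near $\pm\infty$ have expansions
\begin{equation}\label{frob}
\eta_\pm=a_\pm(\pm W)^{-\frac12+\nu}f_1+b_\pm(\pm W)^{-\frac12-\nu}f_2 .
\end{equation}
Here $f_1,f_2$ are holomorphic in $(W,c,k)$ and equal $1$ at $W=0$. The coefficients $a_\pm,b_\pm$ are holomorphic in $(c,k)$ near real points, and real at real points.

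Each half-line problem has essential spectrum $[0,\infty)$. So $-k_\pm^2$ is its lowest eigenvalue, and $k_\pm(c)$ is the largest zero of $b_\pm(c,\cdot)$. The zeros are simple. Indeed, integrating
$$\big(RW^2(\eta\,\partial_k\eta'-\eta'\partial_k\eta)\big)'=2kRW^2\eta^2$$
over the half-line shows that $a_\pm\partial_kb_\pm\ne0$ at a zero. Hence $k_\pm$ are real analytic. There is thus a point $c_0$ at which $k_+-k_-$ vanishes and changes sign.

\step3 \textit{A growing mode.}
Near $(c_0,k_+(c_0))$ write $b_\pm/a_\pm=p_\pm(c,k)(k-k_\pm(c))$. The factors $p_\pm$ do not vanish, and they are real at real points. For $\mathrm{Im}\,c>0$ we have $-W=e^{i\pi}W$ in \eqref{frob}. So $\eta_+$ and $\eta_-$ are proportional exactly when $b_+/a_+=e^{-2\pi i\nu}b_-/a_-$, that is,
\begin{equation*}
k=k_-(c)+\frac{p_+}{p_+-e^{-2\pi i\nu}p_-}\big(k_+(c)-k_-(c)\big).
\end{equation*}
The implicit function theorem gives a holomorphic solution $k(c)$ near $c_0$. The fraction is not real at $c_0$, since $0<2\nu<1$. So $\mathrm{Im}\,k(c)$ changes sign at $c_0$ along the real axis. It must then vanish at an interior point of a small upper half-circle centered at $c_0$. At that point $k>0$ and $\mathrm{Im}\,c>0$.
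\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\step1 \textit{The frozen problem.}
As $Y_0$ varies, with $\alpha=A(0,Y_0)$, the number $J=(1-\gamma)\delta/(\gamma^2\lambda_0\alpha^2)$ takes every value in $[\mathrm{Ri}_0,\infty)$. By Lemma \ref{spec} we can choose $Y_0$ so that $J$ is unstable. Let $k$ be a corresponding wave number. Set
$$x=\ve^{-1}Y_0+dx',\qquad b=dr,\qquad t=\delta\ve t',\qquad X=\ve x',$$
and replace $(\phi,q)$ by $(d\phi,\ve q)$. We look for solutions of \eqref{L} with $F=0$ in the form $e^{ikx'}(\vt,\phi,q)(t',X,r)$, supported in $|X|\le1$. The third equation of \eqref{L} is taken as the definition of $V$.

By Proposition \ref{ref}, for $t'\le\ve^{-1}$ the system is a perturbation of
\begin{equation}\label{frozen}
\begin{gathered}
(\partial_{t'}+ik\alpha U)\vt=ikN_0\phi,\qquad V=(-\phi_r+\sigma_0\vt,\ ik\phi),\\
(\partial_{t'}+ik\alpha U)V+R^{-1}(ikq,q_r)+N_0\vt e_2=0,
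\end{gathered}
\end{equation}
where $N_0^2=-\delta gR'/R$ and $\sigma_0=-\alpha\gamma N_0/(\delta R)$. The perturbation is $\ve$ times a differential operator in $(t',X)$ acting on $(\vt,\phi,\phi_r,q)$. Its coefficients are bounded with all their $(t',X)$-derivatives. We extend them by zero to $r<-1/d$.

Eliminating $q$, we view \eqref{frozen} as an ordinary differential equation for $(\vt,\phi)\in e^{-k|r|/2}(L^2\times H^1)$. Let $\psi=(\partial_{t'}+ik\alpha U)\phi$. Taking the curl of $R$ times the second line gives
$$(R\psi_r)_r-k^2R\psi=-ikRN_0\vt+2ik\alpha(RU'\phi)_r .$$
The right side is in $L^2$ and supported in $[0,1]$. So the generator is $-ik\alpha U$ plus a compact operator, and its spectrum in the open right half-plane consists of isolated eigenvalues. With $\vt=N_0\eta$, the eigenvalue equation is \eqref{TG}. Hence there is an eigenvalue of largest real part $\mu>0$. Its eigenfunction has $\eta$ and $\phi$ smooth and exponentially decreasing. The semigroup is $O(e^{\mu't'})$ for every $\mu'>\mu$.

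\step2 \textit{A wave packet.}
Fix $L>0$, let $t'\le L|\log\ve|$, and take $\mu'=\mu+1/(2L)$. Start from the growing mode multiplied by a bump function of $X$. Correct it successively by solving \eqref{frozen}, with zero data and with the previous error as a source. The $j$-th corrector and its $(t',X)$-derivatives are $O(\ve^je^{\mu't'})$. So the correctors are $O(\ve^{1/2})$ relative to the leading term. After finitely many steps the error is smaller than any prescribed power of $\ve$. Cutting off $\phi$ and $q$ near $r=-1/(2d)$ adds an exponentially small error and restores the boundary condition.

Estimate \eqref{crude} does not use \eqref{MH}, and it allows a source in the equation for $\vt$. Up to the time $t_1=\delta\ve L|\log\ve|$, it shows that errors grow at most by a factor $\ve^{-CL}$. So the exact solution of \eqref{L} with the same data is close to the wave packet. Take its real or imaginary part, and put $\varrho_0=-\rho_b\eta/h$ at $t=0$. Normalize so that $\|\varrho_0\|_{H^s}+\|\bv_0\|_{H^s}=\ve^n$. Then
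\begin{equation}\label{grow}
\|\bv(t_1)\|_{L^2}\ge c\,\ve^{n+C_s-\mu L},
\end{equation}
where $C_s$ depends only on $s$.

\step3 \textit{The nonlinear flow.}
On $[0,t_1]$, estimate \eqref{crude} replaces Proposition \ref{main}. The argument of Section \ref{S6} therefore applies there, with exponents that now depend on $L$ but not on $n$. For $n$ large we get two exact solutions, one for the perturbation $(\varrho_0,\bv_0)$ and one for the perturbation $0$.

The difference of their linear parts $\Xi(0)$ solves $\mathcal L\xi+\varrho\ba+\nabla q=0$. Write $\varrho=-\rho_b\eta^0/h$ with $\Dd\eta^0=0$. The proof of Lemma \ref{good} applies with $\eta=\xi\cdot\bn+\eta^0$, so this difference is the solution of Step 2. By \eqref{fp}, the two exact velocity fields differ by $\bv+O(\ve^{2n-C(L,s)})$ in $L^2$.

Choose $L$ with $\mu L>C_s+m$, and then $n>C(L,s)$. By \eqref{grow}, for small $\ve$ one of the two solutions is at distance more than $\ve^{n-m}$ from the reference flow at time $t_1$.
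\end{proof}

\end{document}
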